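\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\ch}{\rightsquigarrow}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inter}{\operatorname{int}}

\title{A classification of global explosions for dissipative planar diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture of Newhouse and Palis attributes explosions in generic families of planar diffeomorphisms to saddle-nodes and tangencies. Sander and Yorke proved the analogue for interval maps. We treat all area-contracting $C^{1+\alpha}$ embeddings of the disc, with no genericity assumption and no smallness assumption on the Jacobian. We show that the closure of an unstable manifold can jump, and a chain connection between saddles can appear, only at a degenerate periodic orbit or a tangency between periodic orbits. The same two mechanisms account for every $\Omega$-explosion outside wandering domains.
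\end{abstract}

\section{Introduction}

A small change of parameter can make an attractor suddenly larger, or create recurrence in a region where there was none. The first event is called a {\bf crisis}~\cite{GOY} and the second an {\bf explosion}. In the familiar examples, such as the H\'enon and Ikeda families, a periodic orbit is responsible. Either it undergoes a saddle-node bifurcation, or one of its invariant manifolds becomes tangent to another. The conjecture of Newhouse and Palis~\cite{NP}, in the form given in~\cite{SY}, asserts that generic planar families have no other mechanism. Sander and Yorke~\cite{SY} proved this for generic families of interval maps, and proposed the planar case as the next step.

For an interval map, a chain can leave an invariant interval only through a periodic endpoint. In the plane the interval becomes a continuum, whose boundary dynamics need not be periodic. Indeed, let an unstable branch spiral onto a semistable invariant circle with irrational rotation number. When the circle disappears the closure of the branch jumps, although no periodic orbit of the bifurcating map is involved. We show that area contraction rules out all such aperiodic exits.

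Several planar results are close to ours. Newhouse, Palis and Takens~\cite{NPT} treat first bifurcations at which the limit set has finitely many orbits. Alligood, Sander and Yorke~\cite{ASY} start from a heteroclinic tangency and decide whether it causes an explosion. Alligood and Yorke~\cite{AY} study accessible saddles by means of prime ends. Horita, Muniz and Sabini~\cite{HMS} show that hyperbolicity can be lost without a periodic bifurcation. Bonatti and Crovisier~\cite{BC} replace chains by orbits for $C^1$-generic maps, but a map at a bifurcation value need not be generic. Crovisier and Pujals~\cite{CP} introduced mildly dissipative maps, whose stable manifolds are assumed to separate the disc. With Tresser~\cite{CPT}, they described the chain recurrent set of those with zero entropy. We assume neither mild dissipation nor zero entropy.

Borrowing a word from~\cite{SY}, we call a point a {\bf barricade} if it is a degenerate periodic point or a tangency between periodic saddles. We write $x\ch z$ if there are $\epsilon$-chains from $x$ to $z$ for every $\epsilon>0$. Hypothesis H1 says that the map is an area-contracting $C^{1+\alpha}$ embedding of a disc $D$ into its interior. We prove the following two theorems.

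\begin{theorem}[Classification of crises]\label{T:crisis}
Let $f_\lambda$ depend continuously on $\lambda$ in the $C^1$ topology, and let $f=f_{\lambda_0}$ satisfy H1. Let $p,q$ be hyperbolic saddles of $f$, with continuations $p_\lambda,q_\lambda$.
\begin{enumerate}
\item[(a)] If $\overline{W^u(p_\lambda)}$ is discontinuous at $\lambda_0$ in the Hausdorff metric, then $\overline{W^u(p)}$ contains a barricade.
\item[(b)] If $p\ch q$, but $p_\lambda\ch q_\lambda$ fails for parameters arbitrarily close to $\lambda_0$, then there is a barricade $c$ with $p\ch c\ch q$.
\end{enumerate}
\end{theorem}

\begin{theorem}[General explosion classification]\label{T:general}
Assume H1. Let $x\in\inter D$ lie in no wandering domain, and let $x\ch z$. Suppose that $x$ and $z$ have neighborhoods $N$ and $N'$ with $f^n(N)\cap N'=\emptyset$ for all $n\ge1$. Then the iterates of $N$ accumulate on a barricade $c$ with $c\ch z$.

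In particular, every global explosion outside the wandering domains is due to a barricade. Under the generic hypothesis H3, the chain component of the explosion point contains a saddle-node or a tangency between periodic orbits.
\end{theorem}

Here a global explosion point is one that is chain recurrent but still wandering at the bifurcation, as in a classical $\Omega$-explosion. Theorem~\ref{T:crisis} has no exceptional cases, but we do not prove the whole conjecture. We leave open maps that do not contract area, explosion points in wandering domains, and explosion points that are already nonwandering at the bifurcation. Wandering domains do occur for smooth planar maps~\cite{CV}.

Section~\ref{S:def} contains the definitions. In Section~\ref{S:tan} we obtain tangencies from contacts between an invariant continuum and a stable manifold. Section~\ref{S:aper} deals with aperiodic limit sets. Section~\ref{S:main} combines the two and proves the theorems.

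\section{Basic definitions\label{S:def}}

Let $D$ be the closed unit disc. We use the following hypotheses.

\begin{enumerate}
\item[\bf H1] $f:D\to\inter D$ is a $C^{1+\alpha}$ embedding, $0<\alpha\le1$, and $b:=\max|\det Df|<1$.
\item[\bf H2] $f$ preserves orientation and $b\le1/100$.
\item[\bf H3] $f$ has at most one orbit that is a nonhyperbolic periodic orbit or an orbit of tangency. A nonhyperbolic orbit is a codimension one saddle-node or period doubling orbit.
\end{enumerate}

H2 is a normalization, which holds after replacing $f$ by an iterate. {\em We assume H1 and H2 until the proofs of the two main theorems.} H3 is the planar form of the generic hypothesis in~\cite{SY}. It is used only for the last sentence of Theorem~\ref{T:general}.

Extend $f$ to a diffeomorphism of the plane. Points outside $D$ have all their preimages outside $D$. A set $A$ is invariant if $f(A)=A$. A continuum in $D$ is {\bf periodic} if it is invariant under an iterate of $f$. Every periodic continuum lies in
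\[
\Lambda=\bigcap_{n\ge0}f^n(D).
\]
This is a nested intersection of discs, and it has zero area. Its complement is connected and dense, so no compact subset of $\Lambda$ separates the plane.

We use two theorems of Janiszewski~\cite{New}. If two compact sets have connected intersection and neither separates two given points, then their union does not separate them. If two continua have disconnected intersection, then their union separates the plane. Consequently,
\begin{equation}\label{E:tree}
\begin{gathered}
\text{$\Lambda$ contains no Jordan curve, and}\\
\text{any two continua in $\Lambda$ have connected intersection.}
\end{gathered}
\end{equation}

\begin{definition}[Chains]
An {\bf $\epsilon$-chain} from $x$ to $z$ is a sequence $x=x_0,\dots,x_n=z$ in $D$, with $n\ge1$ and $|f(x_{i-1})-x_i|<\epsilon$. A point $x$ is {\bf chain recurrent} if $x\ch x$. Its {\bf chain component} is then $\{y:x\ch y\ch x\}$.
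\end{definition}

The relation $\ch$ is closed and transitive. If $x\ch z$, then $f(x)=z$ or $f(x)\ch z$. Sorting chains by their length modulo $m$ gives
\begin{equation}\label{E:iterate}
x\ch z\ \Longrightarrow\ \text{for some $1\le j\le m$, either $f^j(x)=z$ or $f^j(x)\ch z$ under $f^m$.}
\end{equation}

\begin{definition}[Global explosions]
A {\bf global explosion point} of a family $f_\lambda$ is a pair $(x,\lambda_0)$ such that $x$ is chain recurrent for $f_{\lambda_0}$, but has a neighborhood $N$ with $f_{\lambda_0}^n(N)\cap N=\emptyset$ for all $n\ge1$.
\end{definition}

\begin{remark}
A return of an open set to itself persists under perturbation. Hence an explosion point in the sense of~\cite{SY} is global whenever, on one side of $\lambda_0$, no orbit returns to a fixed neighborhood of $x$. Also, a wandering point of $f_{\lambda_0}$ that is a limit of nonwandering points of $f_\lambda$ as $\lambda\to\lambda_0$ is a global explosion point.
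\end{remark}

\begin{definition}[Wandering domains]
A {\bf wandering domain} is a connected open subset of $\inter D$ whose forward images are pairwise disjoint, and none of whose points converges to a periodic orbit.
\end{definition}

\begin{definition}[Barricades]
A periodic point is a {\bf sink} if its orbit is asymptotically stable. It is a {\bf saddle} if near it some iterate of $f$ is topologically conjugate to $(\xi,\eta)\mapsto(2\xi,\eta/2)$. Otherwise it is {\bf degenerate}. A {\bf tangency} is a point where the unstable manifold of a saddle meets the stable manifold of a saddle nontransversally. A {\bf barricade} is a degenerate periodic point or a tangency.
\end{definition}

These notions do not change when $f$ is replaced by an iterate. Every periodic point has a multiplier inside the unit circle. By center manifold reduction, a degenerate point either has multiplier $1$, or has multiplier $-1$ and is a limit of points of twice its period. Thus under H3 it is a saddle-node. The same reduction shows that the stable and unstable manifolds of a saddle are $C^1$ curves.

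Removing the saddle splits each of these curves into two {\bf branches}. Unstable branches lie in $\Lambda$. A stable branch that does not lie in $\Lambda$ contains points outside $D$. For a branch $\Gamma\subset\Lambda$, let $\lim\Gamma$ be the set of limits of sequences that tend to the far end of $\Gamma$.

\begin{definition}
A compact arc in $D$ is {\bf shrinking} if the diameters of its forward images tend to zero. A set $X$ is {\bf absorbed} by $A$ if $\dist(f^n(x),A)\to0$ uniformly for $x\in X$.
\end{definition}

\begin{lemma}\label{L:absorb}
Let $A\subset D$ be compact and invariant. Let $V$ be a bounded open set whose boundary lies in the union of $A$ and finitely many shrinking arcs, each of which meets $A$. Then $V$ is absorbed by $A$.
\end{lemma}

\begin{proof}
We have $V\subset D$, so $f^n(V)$ has area at most $\pi b^n$. Each of its points is therefore within $b^{n/2}$ of its boundary. That boundary approaches $A$ uniformly.
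\end{proof}

\section{Contacts and tangencies\label{S:tan}}

Let $A$ be a periodic continuum with more than one point, and let $q\in A$ be a saddle. A {\bf box} at $q$ is a square $B=[-1,1]^2\subset\inter D$, not containing $A$, in coordinates in which an iterate $g$ with $g(A)=A$ is $g(\xi,\eta)=(2\xi,\eta/2)$. An open quadrant is {\bf occupied} if it contains points of $A$ arbitrarily close to $q$, and {\bf free} otherwise. We take $B$ so small that free quadrants miss $A$.

\begin{definition}[Crossing]
Let $S$ be the stable branch that begins along the positive $\eta$-axis. A set {\bf crosses} $S$ if it contains a continuum in $\inter B\cap\{\eta>0\}$ with points on both sides of the axis.
\end{definition}

For a periodic continuum this does not depend on the box. If $A$ crosses $S$, then both quadrants next to $S$ are occupied.

\begin{lemma}\label{L:local}
\begin{enumerate}
\item[(a)] Both branches bounding an occupied quadrant meet $A$. A branch that lies in $\Lambda$ and meets $A$ lies in $A$.
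\item[(b)] Suppose $S\not\subset A$. The box can be chosen so that the segments $\eta=2^{-k}$, $k\ge0$, miss $A$, and so that the following holds. In an occupied quadrant next to $S$, each band between consecutive segments contains a {\bf strand}, that is, a continuum in $A$ joining $S$ to the vertical side of $B$.
\item[(c)] Suppose $S\not\subset\Lambda$. If $\Gamma\subset\Lambda$ is arcwise connected and $\overline\Gamma$ crosses $S$, then $\Gamma$ meets $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An orbit that passes close to $q$ through a quadrant passes close to fixed fundamental domains of both bounding branches. If $A$ contains a point $u$ of a branch in $\Lambda$, then it contains $g(u)$. By~\eqref{E:tree} it contains the arc between them, and hence the branch.

(b) A short horizontal segment through a point of $S\setminus A$ misses $A$, and so do its images. Rescaling $\eta$ gives the required segments. Suppose the quadrant $\xi,\eta>0$ is occupied. By invariance, the top band contains points of $A$ with arbitrarily small $\xi>0$. Their components in the intersection of $A$ with this band reach a vertical side of $B$. If one component meets the axis, a forward image of it contains a strand. Otherwise a Hausdorff limit of these components is a strand. Images of one strand give strands in all lower bands, and we rescale again.

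(c) Suppose $\Gamma\cap S=\emptyset$. A crossing continuum is covered by the closures of $\Gamma\cap\{\xi>0\}$ and $\Gamma\cap\{\xi<0\}$, so some $s\in S$ lies in both. Choose $t,t'\in S\setminus\Lambda$ with $s$ between them, and join them by a path outside $\Lambda$. Take two points of $\Gamma$ very near $s$, on opposite sides of the axis. Join them by an arc of $\Gamma$ and by a short segment. The resulting closed curve misses the path, but crosses the arc of $S$ from $t$ to $t'$ exactly once. This is impossible.
\end{proof}

The complement $E$ of $A$ in the sphere is simply connected. We use these facts about its compactification by a circle of prime ends~\cite{Pom}.
\begin{itemize}
\item The map $g$ extends to an orientation-preserving homeomorphism of the resulting closed disc.
\item A path in $E$ that converges to a point of $A$ converges to a prime end. Paths with different limits in $A$ give different prime ends.
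\item Connected subsets of $E$ of small diameter have uniformly small diameter in the compactification.
\item Each prime end has a basis of neighborhoods cut off by crosscuts whose diameters tend to zero.
\end{itemize}
The area argument at a fixed prime end in the next proof goes back to Cartwright and Littlewood~\cite{CL} and Mather~\cite{Ma}.

\begin{theorem}[Contact without crossing]\label{T:contact}
Let $A$ be a periodic continuum. Let $S$ be a stable branch that meets $A$, is not contained in $A$, and is not crossed by $A$. Then $A\cap\overline S$ contains either a barricade, or a saddle with an occupied quadrant whose two bounding branches lie in $A$.
\end{theorem}

\begin{proof}
Let $Q$ be the saddle of $S$. Take a box at $Q$ as in Lemma~\ref{L:local}(b), with iterate $g$.

{\em A fixed prime end.} For $k\ge1$, no continuum in $A$ joins the vertical sides of the rectangle $|\xi|\le2^{-k}$ within the $k$th band. Hence a path in $E$ runs through this rectangle from top to bottom. Linking these paths along the horizontal segments gives a path in $E$ that converges to $Q$. It is joined to its image under $g$ by arbitrarily short horizontal segments in $E$. So it defines a fixed prime end.

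By Lemma~\ref{L:local}(a), $S\not\subset\Lambda$. Choose $t\in S\setminus D$, and follow $S$ from $t$ toward $Q$ up to the first point $s$ of $A$. Let $a_n$ be the image of this arc under $g^n$. It lands at $s_n=g^n(s)$ and defines a prime end $\hat s_n$. These prime ends are distinct. Since the circle map has a fixed point, $\hat s_{-n}$ converges monotonically to a fixed prime end $e$ as $n\to\infty$.

{\em A fixed point.} Choose crosscuts $\sigma_j$ defining $e$ and converging to a point $q\in A$. Let $V_j\subset E$ be the side of $\sigma_j$ toward $e$. For large $j$ we have $V_j\subset D$. We claim that
\begin{equation}\label{E:meet}
\sigma_j\cap g(\sigma_j)\ne\emptyset\quad\text{for all large }j.
\end{equation}
Otherwise $V_j$ and $g(V_j)$ are nested, since they are bounded and they intersect. Area contraction excludes $V_j\subset g(V_j)$. If $g(V_j)\subset V_j$, then the arc of prime ends cut off by $\sigma_j$ is forward invariant. It contains some $\hat s_{-n}$, so it contains $\hat s_0$. This is false for large $j$, and~\eqref{E:meet} follows.

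Hence $g(q)=q$. For each large $j$ and all sufficiently large $n$, the arc $a_{-n}$ runs from outside $D$ into $V_j$, so it meets $\sigma_j$. Thus $q\in\overline S$, and $q$ is not a sink. If $q$ is degenerate we are done. Assume that it is a saddle, and take a box $B$ at $q$ for an iterate $h$ of $g$. We may also assume that no stable branch of $q$ bounding an occupied quadrant lies in $A$, since otherwise the second alternative holds.

Choose $u_j\in\sigma_j\cap a_{-n_j}$. Take $n_j$ so large that $a_{-n_j}$ and $h^2(a_{-n_j})$ reach the exterior of $D$ and miss the vertical axis of $B$.

{\em For large $j$, the point $u_j$ is not in an occupied quadrant.} Suppose it is. There is a strand $H$ in the band between $u_j$ and $h^2(u_j)$. Let $J$ be the segment of the vertical axis from $q$ to the farthest point of $H$ on that axis. The unstable side of the quadrant lies in $A$. So $A\cup J\cup\partial B$ separates $u_j$ from $h^2(u_j)$.

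The set $A\cup J$ does not separate these points, because they are joined by following $a_{-n_j}$, the exterior of $D$, and $h^2(a_{-n_j})$. Nor does $A\cup\partial B$, because by~\eqref{E:meet} they are joined within a bounded number of images of $\sigma_j$. These two sets intersect in $A$, which is connected. This contradicts Janiszewski's theorem.

{\em The tangency.} Call a component of the union of the free quadrants and the half-axes that miss $A$ a {\em sector}. Both quadrants next to such a half-axis are free. Some half-axis meets $A$, since $q$ is not isolated in $A$. So each sector is bounded by two half-axes, possibly equal, that meet $A$.

By the previous step, infinitely many $u_j$ lie in one sector. Therefore points of this sector that tend to $q$ tend to $e$. Small crosscuts through the sector, from one bounding half-axis to the other, end on opposite sides of $e$. Thus each side of $e$ corresponds to one bounding half-axis.

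If that half-axis is stable, take a point of $A$ on it, approached from the sector. Its forward orbit under $h$ gives prime ends tending to $e$ from that side. No backward orbit can then tend to $e$ from that side. Hence the $\hat s_{-n}$ approach $e$ from the side of an unstable half-axis. This half-axis lies in $A$. Its points, approached from the sector, give all the prime ends near $e$ on that side. So $s_{-n}$ lies on it for large $n$.

We have found a point where an unstable branch contained in $A$ meets $S$. It is a tangency, because $A$ does not cross $S$.
\end{proof}

\section{Aperiodic limit sets\label{S:aper}}

We recall what we need from Pesin theory; see~\cite{BP} and~\cite[Section 2]{BCS}. Let $\mu$ be an ergodic measure with exponents $\chi^-\le\chi^+$. If $\chi^+<0$, then $\mu$ is carried by a hyperbolic sink. Suppose that $\mu$ is {\bf aperiodic}, that is, not carried by a periodic orbit. Then $\chi^-\le\log b<0\le\chi^+$, and the following statements hold for almost every $y$. We call such points typical.

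\begin{enumerate}
\item[\bf P1] The set $W^s(y)$ of points whose orbits approach that of $y$ exponentially fast is an injectively immersed line of $\mu$-measure zero. The $n$th image of any compact subarc has diameter $O(\beta^n)$ for every $\beta>b$. If $\chi^+>0$, there is also an unstable line $W^u(y)\subset\Lambda$ of measure zero.
\item[\bf P2] Countably many compact {\em blocks} cover a set of full measure. On each block the local stable manifolds vary continuously in the $C^1$ topology. If $\chi^+>0$, so do the local unstable manifolds, and the two families are transverse.
\item[\bf P3] If $\chi^+>0$ and a $C^1$ arc $\Delta$ crosses $W^u(y)$ transversally, then every compact subarc of $W^s(y)$ is a $C^1$ limit of subarcs of backward images of $\Delta$.
\end{enumerate}

In a small piece of a block the local stable manifolds are linearly ordered, and each has measure zero. Using a countable basis of open sets, we obtain a fourth property.

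\begin{enumerate}
\item[\bf P4] Let $\mu(Y)>0$. For almost every $y\in Y$, every neighborhood of $y$ contains subsets of $Y$ of positive measure on both sides of $W^s_{loc}(y)$. If $\chi^+>0$, the same holds for $W^u_{loc}(y)$.
\end{enumerate}

The main tool of this section concerns orbits along which one direction is nearly neutral. Fix $\varepsilon>0$ with $e^{3\varepsilon}<4^\alpha$.

\begin{definition}[Neutral orbits]
An orbit segment $w_0,\dots,w_N$ in $f(D)$, with $N\le\infty$, is {\bf $K$-neutral} if there are matrices $P_l$ with
\[
|\det P_l|=1,\qquad \|P_l\|\le Ke^{\varepsilon l},\qquad
P_{l+1}^{-1}Df(w_l)P_l=\operatorname{diag}(1,J_l).
\]
\end{definition}

Here $|J_l|\le b$ and $\|P_l^{-1}\|=\|P_l\|$. By Oseledets' theorem, if $\chi^+=0$ then a typical forward orbit is $K$-neutral for some $K$.

Use the charts $u\mapsto w_l+\delta4^{-l}P_lu$, and let $B=[-1,1]^2$. In these charts $f$ becomes
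\[
F_l(\xi,\eta)=(4\xi,4J_l\eta)+R_l(\xi,\eta),\qquad R_l(0)=0.
\]
The Lipschitz constant of $R_l$ on $B$ is at most $CK^3\delta^\alpha(e^{3\varepsilon}4^{-\alpha})^l$, where $C$ depends only on $f$. Choose $\delta=\delta(K)$ so that this is at most $1/100$ in the maximum norm, and so that the $l$th chart maps $B$ into $\inter D$ within distance $2^{-l}$ of $w_l$.

Call a $1$-Lipschitz graph over $\xi$ horizontal, and one over $\eta$ vertical. Then $F_l(B)\subset\{|\eta|\le1/20\}$, and $F_l$ maps horizontal graphs to horizontal graphs, preserving their direction. The graph transform gives vertical graphs $\Gamma_l$ through $0$ with $F_l(\Gamma_l)\subset\Gamma_{l+1}$. For finite $N$, pull back $\Gamma_N=\{\xi=0\}$. For $N=\infty$, $\Gamma_l$ is the set of points whose orbits remain in $B$. The maps $F_l$ preserve the two sides of these graphs.

If $N=\infty$ and $w_0$ is a typical point, then $\Gamma_0$ agrees with $W^s_{loc}(w_0)$ near $w_0$. Indeed, by P1 a short arc of the latter remains in all the charts.

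\begin{lemma}[Bridges]\label{L:bridge}
For every $K$ there is $\delta_K>0$ with the following property. Let $w_0,\dots,w_N$ be $K$-neutral. Let $A\subset\inter D$ be a continuum with points within $\delta_K$ of $w_0$ on both sides of $\Gamma_0$. Then
\[
\dist(w_l,f^l(A))\le2^{-l}\qquad\text{for all }l\le N.
\]
If moreover $N=\infty$ and $\diam f^l(A)=O(50^{-l})$, then the orbit of some point of $A$ approaches that of $w_0$ exponentially fast.
\end{lemma}

\begin{proof}
A {\em bridge at time $l$} is a path in $B\cap f^l(\inter D)$, in the $l$th chart, with endpoints in $f^l(A)$ on opposite sides of $\Gamma_l$, of the following form. Its middle part is an arc of $\Gamma_l$, possibly a point. A horizontal graph leaves one end of this arc to the left, and another leaves the other end to the right. Each graph may be followed by a vertical segment in $\{1/2\le|\xi|\le1\}$. We construct a bridge at every time.

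The area of $f^l(D)$ in the $l$th chart is at most $\pi\delta^{-2}(16b)^l$. Choose $l_0=l_0(K)$ so that this is less than $1/20$ for $l\ge l_0$. Join the two given points of $A$ horizontally to $\Gamma_0$. If $\delta_K$ is small, this gives a bridge whose images are bridges up to time $l_0$.

Now take the image of a bridge at time $l\ge l_0$. The images of its vertical segments lie in $\{|\xi|>1\}$. By the area bound, there is $t\in(1/2,1)$ such that each line $\xi=\pm t$ meets $f^{l+1}(D)$ in a set of length less than $1/10$.

If the right endpoint of the image path has $\xi\le t$, its right part is a horizontal graph in $B$, and we keep it. Otherwise the path crosses the line $\xi=t$ exactly once. Let $v$ be the component of $\{\xi=t\}\cap f^{l+1}(\inter D)$ through the crossing point. It is a crosscut of the Jordan domain $f^{l+1}(\inter D)$, and it separates the endpoints of the path. So the continuum $f^{l+1}(A)$ meets $v$. Cut the path at the crossing point, and continue along $v$ to a point of $f^{l+1}(A)$. This point has $|\eta|\le3/20$, so it is to the right of $\Gamma_{l+1}$. Doing the same on the left gives a bridge at time $l+1$.

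This proves the first assertion. Under the extra hypothesis, the diameter of $f^l(A)$ in the $l$th chart tends to zero. This set has points with $|\eta|\le3/20$ on both sides of $\Gamma_l$. For large $l$ it therefore lies in $B$ and meets $\Gamma_l$.
\end{proof}

A {\bf cut} through $y$ is a subarc of $W^s(y)$ through $y$ with endpoints on $\partial D$ and interior in $\inter D$. The use of such arcs comes from~\cite{CP}, where their existence is a hypothesis.

\begin{lemma}\label{L:cuts}
Every typical point of an aperiodic ergodic measure lies on a cut. Consequently, a set whose closure contains the support of the measure has points on both sides of that cut.
\end{lemma}

\begin{proof}
The second statement follows from the first by P4. For the first, it suffices to show that typically neither branch of $W^s(y)$ lies in $\Lambda$. Then both branches at $f^{-n}(y)$ leave $D$ for all large $n$, and by recurrence both branches at almost every point leave $D$.

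{\em Positive exponent.} Suppose that $\chi^+>0$ and that a branch lies in $\Lambda$ with positive probability. In a small piece of a block, we may assume that it is the lower branch for a set of positive measure. By P4, choose two points of this set on different stable leaves, and two local unstable leaves passing below both. These four leaves contain a Jordan curve in $\Lambda$, contrary to~\eqref{E:tree}.

{\em Limits of branches.} Let $\nu$ be any aperiodic ergodic measure. We claim that a $\nu$-typical point $h$ belongs to $\lim H$ for no branch $H\subset\Lambda$ of a stable line as in P1.

Up to a null set, there are countably many sets $Y$, each in a block and each with a constant $\delta'>0$, having the following property. A subarc of such a branch $H$, with points within $\delta'$ of $h'\in Y$ on both sides of $W^s_{loc}(h')$, meets $W^s(h')$. This follows from the cuts just obtained if $\nu$ has a positive exponent, and from Lemma~\ref{L:bridge} and P1 otherwise.

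Let $h\in Y$ satisfy P4. Suppose that $p_i\to h$, where the $p_i$ tend to the far end of $H$. Only finitely many $p_i$ lie on the compact arc $W^s_{loc}(h)$. We may assume that all lie to its right and are very close to $h$. There is a set of positive measure of points $h'\in Y$ whose local leaves pass between $h$ and $p_1$. Each such leaf separates $p_1$ from $p_i$ locally for large $i$. So $H$ meets all these $W^s(h')$, and they coincide. This contradicts P1 and proves the claim.

{\em Zero exponent.} Suppose that $\chi^+=0$ and that a branch lies in $\Lambda$ with positive probability, hence almost surely. Let $C(y)$ be the closure of the union of the branches of $W^s(y)$ that lie in $\Lambda$. Let $T(y)\subset C(y)$ be the union of their sets $\lim H$. These are measurable families of nonempty compact sets, with $f(C(y))=C(f(y))$ and $f(T(y))=T(f(y))$.

The Krylov--Bogolyubov theorem for random compact sets~\cite[Section 1.6]{Ar} gives an $(f\times f)$-invariant probability with first marginal $\mu$, carried by $\{(y,h):h\in T(y)\}$. We may take it ergodic. By the claim, its second marginal is periodic. So there is a periodic point $q$ such that $Y=\{y:q\in C(y)\}$ has positive measure.

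For $y^\pm\in Y$, the set $C(y^-)\cup C(y^+)$ is a continuum. By P4 and Lemma~\ref{L:bridge}, there is a set of triples $(y^-,y,y^+)$ of positive $\mu^3$-measure for which
\[
\dist\bigl(f^l(y),\,C(f^l(y^-))\cup C(f^l(y^+))\bigr)\to0.
\]
Poincar\'e recurrence for $\mu^3$ gives $y\in C(y^-)\cup C(y^+)$ for almost every such triple. But almost surely $y\notin W^s(y^\pm)$ by P1, and $y\notin T(y^\pm)$ by the claim. This is a contradiction.
\end{proof}

We can now treat the two kinds of aperiodic measure on an invariant continuum.

\begin{theorem}[Positive exponents]\label{T:positive}
Let $A$ be an invariant continuum carrying an aperiodic ergodic measure with $\chi^+>0$. Then each typical point has a neighborhood that is absorbed by $A$.
\end{theorem}

\begin{proof}
Let $y$ be typical. By Lemma~\ref{L:cuts}, $A$ has points on both sides of the cut through $y$. Since $A$ is a continuum in $\inter D$, it meets every arc uniformly close to that cut. If some point of $W^u(y)$ were outside $A$, a short transversal there would miss $A$. So would all its preimages, contradicting P3. Hence $W^u(y)\subset A$.

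By P2 and P4, $y$ is inside a quadrilateral bounded by two stable and two unstable arcs of typical points. Apply Lemma~\ref{L:absorb}.
\end{proof}

The next proof uses Pliss times to obtain uniform charts, as in~\cite{CP}.

\begin{theorem}[Zero exponents]\label{T:zero}
Let $A$ be an invariant continuum. Let $Y\subset A$ be a nonempty compact invariant set, all of whose ergodic measures are aperiodic with $\chi^+=0$. Then $Y$ has a neighborhood $V$ such that every $w\in\Lambda$ with $\alpha(w)\subset V$ belongs to $A$ or is a hyperbolic sink.
\end{theorem}

\begin{proof}
Choose $M\ge0$ with $\|Df\|\le e^M$, and put
\[
\theta=\frac{\varepsilon}{2(M+\varepsilon)},\qquad \kappa=\min\{\varepsilon/2,\theta/24\}.
\]
Since all top exponents on $Y$ vanish, the uniform subadditive ergodic theorem~\cite{Sch} gives $m$ with $\|Df^m\|<e^{\kappa m}$ on $Y$. So there are $C$ and a neighborhood $V_1\subset f(D)$ of $Y$ such that $\|Df^n\|\le Ce^{\kappa n}$ along orbit segments in $V_1$. Put $K=C+1$.

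{\em Step 1. There are $n_0$ and an open set $V_2$, with $Y\subset V_2\subset V_1$, such that every orbit segment $w_0,\dots,w_n$ in $V_2$ with $n\ge n_0$ satisfies}
\begin{equation}\label{E:attract}
\|Df^n(w_0)\|\ge e^{-\kappa n}\ \Longrightarrow\ \dist(w_n,A)\le e^{-8\kappa n}.
\end{equation}

Let $G_k$ be the set of points with a neighborhood such that every $K$-neutral segment of finite length $N\ge k$ starting there ends within $2^{-N}$ of $A$. These sets are open and increasing.

Their union contains every typical point $y$ of every ergodic measure on $Y$. To see this, take $K$-neutral segments whose lengths tend to infinity and whose initial points tend to $y$. Along a subsequence all the matrices $P_l$ converge. The graphs $\Gamma_0$ then converge to the graph of the limiting infinite orbit, which agrees with $W^s_{loc}(y)$ near $y$. By P4, $A$ has points arbitrarily near $y$ on both sides of it. So Lemma~\ref{L:bridge} applies to all late segments of the subsequence.

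By compactness of the set of invariant probabilities on $Y$, there is $k$ such that they all give $G_k$ measure greater than $1-\theta/2$. By weak compactness again, we may choose $V_2$ and $n_0\ge2k/\theta$ so that a segment of length $n\ge n_0$ in $V_2$ spends fewer than $\theta n/2$ times outside $G_k$.

Suppose such a segment has $\|Df^n(w_0)\|\ge e^{-\kappa n}$. Let $e_0$ be a unit vector most contracted by $Df^n(w_0)$, and let $e_j$ be its normalized images. Put
\[
u_j=\frac{|\det Df(w_j)|}{|Df(w_j)e_j|}.
\]
Then $u_j\le e^M$ and $u_0\cdots u_{n-1}=\|Df^n(w_0)\|$. By Pliss's lemma, at least $(\varepsilon-\kappa)n/(M+\varepsilon)\ge\theta n$ indices $i<n$ satisfy
\[
U_l:=u_i\cdots u_{i+l-1}\ge e^{-\varepsilon l}\qquad(0\le l\le n-i).
\]
For each such $i$, the segment $w_i,\dots,w_n$ is $K$-neutral: take $P_l$ with columns $Df^l(w_i)e_i^\perp$ and $e_{i+l}/U_l$. One of these indices has $w_i\in G_k$ and $n-i\ge\theta n/2$. Hence $\dist(w_n,A)\le2^{-\theta n/2}\le e^{-8\kappa n}$.

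{\em Step 2. There is $d_0>0$ such that the following holds for $0<d\le d_0$. If the closed $2\sqrt d$-balls about $w_0,\dots,w_n$ lie in $V_2$ and $\dist(w_0,A)\le d$, then $\dist(w_n,A)\le2\sqrt d$.}

We use induction on $n$, for all $d$ at once. Let $I$ be a shortest segment from $w_0$ to $A$. Let $I'$ be its longest initial subsegment whose images up to time $n$ all have length at most $\sqrt d$. If $I'=I$, we are done.

Otherwise some $f^j(I')$ with $1\le j\le n$ has length $\sqrt d$. Then some $w'\in I'$ has $\|Df^j(w')\|\ge d^{-1/2}$. Thus $Ce^{\kappa j}\ge d^{-1/2}$. For small $d_0$ this forces $j\ge n_0$, and~\eqref{E:attract} gives
\[
\dist(f^j(w'),A)\le C^8d^4\le d/4.
\]
The orbit of $w'$ stays within $\sqrt d$ of that of $w_0$ up to time $n$. The induction hypothesis, applied from time $j$ with $d/4$, gives $\dist(f^n(w'),A)\le\sqrt d$. This proves Step 2.

{\em Step 3.} Take an open $V\supset Y$ with $\overline V\subset V_2$, and let $\alpha(w)\subset V$. Choose an ergodic measure on $\alpha(w)$. If it is carried by a hyperbolic sink, then $w$ lies on the orbit of that sink. Otherwise its top exponent is nonnegative, and~\eqref{E:attract}, applied to a typical orbit, shows that $\alpha(w)$ meets $A$. Fix $n_1$ with $f^{-n}(w)\in V$ for all $n\ge n_1$. Applying Step 2 from preimages of $w$ arbitrarily close to $A$ gives $f^{-n_1}(w)\in A$.
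\end{proof}

\section{General explosion classification\label{S:main}}

We first remove the second alternative in Theorem~\ref{T:contact}. The first-entry argument that ends the next proof is the one used by Pixton~\cite{Pi} and Oliveira~\cite{Ol} to find homoclinic points.

\begin{lemma}\label{L:trapped}
If a stable branch $S$ of a saddle lies in $\Lambda$, then $\overline S$ contains a barricade.
\end{lemma}

\begin{proof}
Suppose not. Then the union $X$ of the finitely many images of $\overline S$ contains no barricade. It contains no sink. It carries no aperiodic measure, since by Lemma~\ref{L:cuts} an image of $S$ would otherwise meet a cut. So every nonempty compact subset of $X$ that is invariant under an iterate contains a saddle.

Let $\Gamma\subset X$ be a branch. By Lemma~\ref{L:local}(a) it lies in a single image of $\overline S$. By Lemma~\ref{L:local}(c), $\overline\Gamma$ therefore crosses no stable branch that leaves $\Lambda$.

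It follows that $\Gamma$ meets no branch of the opposite type. Indeed, if the stable one of two such branches leaves $\Lambda$, their intersection is a tangency by what we just proved. If it lies in $\Lambda$, the two branches meet along a whole orbit of an iterate, and by~\eqref{E:tree} they share an arc. Either way $X$ would contain a tangency.

The set $\lim\Gamma$ contains a saddle. Points far along $\Gamma$ do not lie on the axes of a box at any saddle of $\lim\Gamma$. So $\overline\Gamma$ occupies a quadrant at every such saddle, and contains one of its unstable branches.

Consider the nonempty compact invariant subsets of $X$ that contain an unstable branch of each of their saddles. By the last paragraph, the closure of the orbit of any unstable branch in $X$ is such a set, and such branches exist. The family is closed under nested intersections, so it has a minimal element $X_0$. The closure of each branch in $X_0$ contains an unstable branch. Hence the orbit of each branch in $X_0$ is dense in $X_0$.

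Let $A$ be the closure of an unstable branch in $X_0$. It occupies some quadrant. If the stable branch bounding that quadrant is not in $A$, apply Theorem~\ref{T:contact}. In either case we obtain a saddle $q$ with an occupied quadrant, say $\xi,\eta>0$, whose unstable and stable bounding branches $L$ and $S'$ both lie in $A$.

By density, some $\overline{f^i(L)}$ occupies this quadrant, so it contains $\overline L$. Since $L$ is periodic, iterating this inclusion shows that the two closures are equal. Thus $L$ itself enters the quadrant arbitrarily near $q$. The same argument applies to $S'$.

Put $R=\{0<\xi,\eta\le1,\ \xi\eta\le1/16\}$. Let $p$ and $p'$ be the first points of $L$ and $S'$ in $R$, starting from $q$. If $g$ is the iterate used in the box, then $g^{-1}(p)\notin R$ and $g(p')\notin R$. Hence $p$ has $\eta>1/2$ and lies above the diagonal, while $p'$ has $\xi>1/2$ and lies below it. Close the arc of $L$ from $q$ to $p$ with the segment $[p,q]$. Close the arc of $S'$ from $q$ to $p'$ with $[p',q]$. Since $L\cap S'=\emptyset$, these two Jordan curves meet only at $q$, and they cross there. This is impossible.
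\end{proof}

\begin{theorem}[Crossing or barricade]\label{T:cross}
Let a periodic continuum $A$ meet a stable branch $S$ of a saddle $Q$. Then either $A$ contains a barricade $c$ with $c\ch Q$, or $S\not\subset\Lambda$ and $A$ crosses $S$. In the second case $W^u(Q)\subset A$.
\end{theorem}

\begin{proof}
Every point of $\Lambda\cap\overline S$ chains to $Q$. If $S\subset\Lambda$, then $S\subset A$ and Lemma~\ref{L:trapped} applies. If $S\not\subset\Lambda$ and $A$ does not cross $S$, apply Theorem~\ref{T:contact}. In its second alternative, Lemma~\ref{L:trapped} gives a barricade in $A$ that chains to a saddle in $\overline S$, and hence to $Q$. The last assertion follows from Lemma~\ref{L:local}(a).
\end{proof}

The next theorem is the planar counterpart of the fact, used in~\cite{SY}, that chains leave an invariant interval through a periodic endpoint.

\begin{theorem}[Exits from a continuum]\label{T:exit}
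Let $A$ be an invariant continuum, let $z\in D\setminus A$, and put $Z=\{y:y\ch z\}$. If $A\cap Z\ne\emptyset$, then $A\cap Z$ contains a barricade or a saddle $q$ with $W^u(q)\not\subset A$.
\end{theorem}

\begin{proof}
Suppose it contains neither. The set $A\cap Z$ is compact and invariant. It contains no sink, because chains cannot leave the orbit of a sink. Thus its periodic points are saddles whose unstable manifolds lie in $A$. In particular, $A$ is not a point.

Only finitely many of these saddles have a stable branch that misses $A$. Such a branch defines a periodic prime end of the complement of $A$, and all periodic prime ends have the same period $m$. So these saddles are fixed by $f^m$, and an accumulation point would be a degenerate periodic point in $A\cap Z$.

Let $U$ be a closed neighborhood of $A$ that misses $z$ and a compact fundamental domain of each of these branches. Define
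\[
\mathcal B=\{w\in\Lambda\setminus A:\ f^{-n}(w)\in U\cap Z\text{ for all }n\ge1\},\qquad
Y=A\cap\overline{\bigcup_{w\in\mathcal B}\alpha(w)}.
\]
Let $P$ be the set of all points $f^{-n}(w)$ with $w\in\mathcal B$ and $n\ge1$. Observe that
\begin{equation}\label{E:safe}
\text{if $O$ is open and $O\cap P$ is absorbed by $A$, then $O\cap Y=\emptyset$.}
\end{equation}
Otherwise $O$ would contain infinitely many preimages of some $w\in\mathcal B$, and $\dist(w,A)$ would be zero.

{\em The set $Y$ contains no periodic point.} Let $q\in A\cap Z$ be a saddle, and take a box at $q$ that misses $z$. The horizontal axis lies in $A$, and the vertical axis is absorbed. By~\eqref{E:safe}, it suffices to show that in each quadrant the points of $P$ near $q$ form an absorbed set. Let $S$ and $L$ be the stable and unstable branches bounding the quadrant.

If $S$ misses $A$, points of the quadrant near $q$ have a preimage outside $U$, so they are not in $P$. If $L$ misses $Z$, their forward orbits pass close to a fundamental domain of $L$, and thus leave $Z$ without having met $z$. Again they are not in $P$.

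Suppose finally that $S$ meets $A$ and that there is $u\in L\cap Z$. By Theorem~\ref{T:cross}, $A$ crosses $S$, and the quadrant contains a strand. Let $g$ be the iterate used in the box. The $\omega$-limit set of $u$ under $g$ lies in $\overline L\cap Z$ and carries an ergodic measure.
\begin{itemize}
\item If this measure is aperiodic, a cut separates two points of $L$, by Lemma~\ref{L:cuts}.
\item If it is periodic, then $\overline L$ meets a stable branch of a saddle in $A\cap Z$. By Theorem~\ref{T:cross} and Lemma~\ref{L:local}(c), $L$ meets that branch. The intersection point is in $A\cap Z$, so it is transverse.
\end{itemize}
In both cases a shrinking arc starts on $L$ and leaves it on the side of our quadrant. For the cut, this holds because otherwise an arc of $L$ joining the two points could be pushed off the cut on that side. A backward image of the shrinking arc contains an arc in the quadrant running from $L$ to the top of the box. Together with $L$, the vertical axis and the strand, this arc encloses all points of the quadrant near $q$. They are absorbed by Lemma~\ref{L:absorb}.

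{\em Conclusion.} By Theorem~\ref{T:positive} and~\eqref{E:safe}, $Y$ also carries no aperiodic measure with a positive exponent. So all its ergodic measures are aperiodic with $\chi^+=0$.

Take a small $\rho>0$ that is not the distance from $A$ to any of the countably many hyperbolic sinks. Consider $\epsilon$-chains from a point of $A\cap Z$ to $z$, and their first points at distance at least $\rho$ from $A$. Since $A$ is invariant, the times needed to reach these points tend to infinity as $\epsilon\to0$. A limit point $w_\rho$ therefore belongs to $\mathcal B$. It has $\dist(w_\rho,A)\ge\rho$, while all its preimages are within $\rho$ of $A$. By the choice of $\rho$, it is not a hyperbolic sink.

As $\rho\to0$, the sets $\alpha(w_\rho)$ accumulate only on $Y$. Thus $Y\ne\emptyset$, and for small $\rho$ the point $w_\rho$ contradicts Theorem~\ref{T:zero}.
\end{proof}

We now drop H2 and prove the main theorems.

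\begin{proof}[Proof of the Classification of crises]
Let $g$ be an iterate of $f$ that satisfies H2 and fixes $p$ and $q$. Put $A=\overline{W^u(p)}$. In this proof chains are taken under $g$.

If $q'\ne p$ is a saddle in $A$, then $A$ meets a stable branch of $q'$. Indeed, points of $W^u(p)$ near $q'$ are not in $W^u(q')$, so their backward orbits pass near a fundamental domain of $W^s(q')$. Theorems~\ref{T:cross} and~\ref{T:exit} therefore give
\begin{equation}\label{E:leave}
p\ch z,\ z\notin A\ \Longrightarrow\ A\text{ contains a barricade }c\text{ with }c\ch z.
\end{equation}

(a) Compact arcs of $W^u(p_\lambda)$ vary continuously. So a discontinuity gives a point $z\notin A$ that is a limit of points of $W^u(p_{\lambda_n})$, with $\lambda_n\to\lambda_0$. Orbits of the nearby maps provide chains from $p$ to $z$, and~\eqref{E:leave} applies.

(b) The points $p,q$ lie on different orbits. By~\eqref{E:iterate}, after replacing $p$ by a point of its orbit, $p\ch q$ under $g$. If $q\notin A$, use~\eqref{E:leave}. If $q\in A$, then $A$ meets a stable branch $S$ of $q$. By Theorem~\ref{T:cross} and Lemma~\ref{L:local}(c), either the required barricade exists or $W^u(p)$ meets $S$. A transverse intersection would persist and give $p_\lambda\ch q_\lambda$ for all nearby $\lambda$. So the intersection is a tangency, which is the required barricade.
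\end{proof}

\begin{proof}[Proof of the General explosion classification]
Let $B_r$ be the open disc of radius $r$ about $x$. Choose $0<r_0<r_1$ with $\overline{B_{r_1}}\subset N\cap\inter D$. The disc $B_{r_0}$ is not a wandering domain. So for some iterate $h=f^k$, either $h(B_{r_0})$ meets $B_{r_0}$, or the $h$-orbit of some point of $B_{r_0}$ converges to a fixed point.

Let $g$ be an iterate of $h$ satisfying H2. The forward orbit of $x$ does not contain $z$ at any positive time. By~\eqref{E:iterate}, there is $j\ge1$ with $f^j(x)\ch z$ under $g$. For $r_0<r<r_1$ put
\[
N_r=f^j(B_r),\qquad A_r=\bigcap_{m\ge0}\overline{\bigcup_{n\ge m}h^n(N_r)},\qquad A=\bigcap_rA_r .
\]
Each $A_r$ is connected. In the first case the unions are connected. In the second, all Hausdorff limits of the sets $h^n(\overline{N_r})$ are continua through one point. Hence $A$ is an $h$-invariant continuum.

The set $A$ does not contain $z$. It contains the $\omega$-limit set of $f^j(x)$ under $g$, whose points chain to $z$ under $g$. Suppose that no barricade in $A$ chains to $z$. By Theorem~\ref{T:exit} for $g$, there is a saddle $q\in A$ with $q\ch z$ and $W^u(q)\not\subset A$. By Theorem~\ref{T:cross}, both stable branches of $q$ miss $A$.

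Take a box at $q$ for an iterate $h^m$, and let $F=\{\xi=0,\ 1/2\le|\eta|\le1\}$. For every $r$ sufficiently close to $r_0$, $A_r$ misses $F$. So there is $n_0$ such that the sets $h^n(N_r)$, $n\ge n_0$, miss a fixed neighborhood of $F$.

Choose $w_i\in N_r$ and $n_i\to\infty$ with $h^{n_i}(w_i)\to q$. The preimages of these points under $h^m$ can leave the box only after passing close to $F$. Hence they remain in the box down to a time in $[n_0,n_0+m)$. Passing to a limit, some image of $\overline{N_r}$ under $h$ meets $W^s(q)$.

For $r'>r$, the corresponding image of $N_{r'}$ is then a neighborhood of a point of $W^s(q)$. Thus $W^u(q)\subset A_{r'}$. Letting $r$ and $r'$ tend to $r_0$ gives $W^u(q)\subset A$, a contradiction. So $A$ contains a barricade $c$ with $c\ch z$, and the iterates of $N$ accumulate on $c$.

For a global explosion point, take $z=x$ and $N'=N$. Under H3 there is only one barricade orbit, and it is a saddle-node or a tangency. The iterates of every sufficiently small neighborhood of $x$ accumulate on this whole orbit. Therefore $x\ch c\ch x$, and $c$ lies in the chain component of $x$.
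\end{proof}

\end{document}
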